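\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,geometry}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\T{\mathbb T}
\newcommand\N{\mathcal N}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{Problem}[theorem]{Problem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]

\begin{document}

\title[Landis conjecture and density of states]{The Landis conjecture and the density of states for quasi-periodic Schr\"odinger operators in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $-\Delta+V$ on $\R^d$, $d\ge2$, for a smooth quasi-periodic potential $V$ of any size and with any frequencies. We prove the Landis conjecture for this class, complex potentials included: a solution that decays like $e^{-|x|^{1+\delta}}$ is zero. For real $V$ we prove that the integrated density of states is log-H\"older continuous at every energy, uniformly in the frequencies. This settles the smooth quasi-periodic case of Simon's fourteenth problem in every dimension; the theorem of Bourgain and Klein covers $d\le3$. For analytic potentials with Diophantine frequencies, the decay threshold is exponential up to a power of a logarithm, and the log-H\"older exponent is $1$ up to an iterated logarithm. The proofs combine a logarithmic convexity inequality with a Carleman estimate whose weight is fitted to the arithmetic of the frequencies. This estimate holds on slabs whose width is an arbitrary power of the large parameter.
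\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the operator
\begin{equation}\label{H}
H=-\Delta+V,\qquad V(x)=F(\theta+\Omega x),\qquad x\in\R^d,\quad d\ge2 .
\end{equation}
Here $F$ is a function on $\T^b=\R^b/2\pi\Z^b$, $\theta\in\T^b$ is a phase, and the real $b\times d$ matrix $\Omega$ contains the frequencies. We answer two questions about $H$, both of which come down to unique continuation.

The first is the conjecture of Landis \cite{KL}, in the form recalled in \cite{EKPV2}. It asserts that a solution of $\Delta u=Vu$ with bounded $V$ vanishes if it is $O(e^{-|x|^{1+\delta}})$ for some $\delta>0$. For complex potentials, boundedness alone gives a different exponent.

\begin{theorem}[Meshkov, \cite{Me}]
If $V$ is bounded, $\Delta u=Vu$, and $u=O(e^{-s|x|^{4/3}})$ for every $s$, then $u\equiv0$. On $\R^2$ there are a bounded complex $V$ and a nonzero solution that is $O(e^{-s|x|^{4/3}})$ for some $s>0$.
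\end{theorem}

Bourgain and Kenig \cite{BKe} made the first statement quantitative. Logunov, Malinnikova, Nadirashvili and Nazarov \cite{LMNN} proved the conjecture for real potentials in the plane, by a method special to that case. For periodic potentials it follows from Floquet theory and the estimate of Thomas \cite{Th}; see the survey \cite{Ku}.

The second question concerns real $V$. Let $n_L(I)$ count the Dirichlet eigenvalues of $H$ on $(-L/2,L/2)^d$ that lie in $I$. The measures $L^{-d}n_L$ converge vaguely to the density of states $\N$ \cite{Sh}, whose distribution function is the integrated density of states. Problem 14 in Simon's list \cite{Si} asks whether this function is continuous for ergodic Schr\"odinger operators on $\R^d$.

Craig and Simon proved log-H\"older continuity with exponent $1$ on the line \cite{CS1} and on lattices \cite{CS2}; see also \cite{DS}, and \cite{Bo} for other graphs. Continuity is known for periodic potentials \cite{Th}, and for Anderson models whose single-site law has no atoms \cite{CHK}. The strongest published result for general bounded potentials in the continuum is the following.

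\begin{theorem}[Bourgain--Klein, \cite{BKl}]\label{BK}
Let $V$ be real and bounded, and let $d\le3$. Then, locally uniformly in $\lambda$,
\[
\N([\lambda,\lambda+\varepsilon])\le C\big(\log\tfrac1\varepsilon\big)^{-\kappa_d},\qquad \kappa_1=1,\quad \kappa_2=\tfrac14,\quad\kappa_3=\tfrac18 .
\]
\end{theorem}

The restriction $d\le3$ comes from Meshkov's exponent. Bourgain and Klein observe that a quantitative unique continuation principle with exponent $1+$ would give every dimension, with $\kappa_d=\frac12-$.

Results specific to multidimensional quasi-periodic operators have mostly been perturbative. Parnovski and Shterenberg \cite{PS} obtained the high energy expansion of the integrated density of states under arithmetic conditions. Karpeshina, Parnovski and Shterenberg \cite{KPS} showed that the absolutely continuous spectrum of a generic operator contains a half-line. Neither result excludes an atom of $\N$ at a given energy. For recent H\"older estimates on lattices, see \cite{CSZ}. This leaves the following question.

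\begin{Problem}\label{prob}
Do the Landis conjecture and the continuity of the integrated density of states hold for \eqref{H} in every dimension, with no smallness assumption on $F$ and no condition on $\Omega$?
\end{Problem}

We show that both hold when $F$ is smooth.

\subsection{Main results}

Write $F=\sum_{n\in\Z^b}F_ne^{in\cdot\theta}$ and $\|F\|_m=\sum_n(1+|n|)^m|F_n|$. We call $\Omega$ \emph{Diophantine} if there are $c_1>0$ and $\nu\ge0$ with
\[
|\Omega^Tn|\ge c_1|n|^{-\nu}\qquad\text{for all }n\in\Z^b\setminus\{0\}.
\]
Almost every $\Omega$ is Diophantine. For such $\Omega$ we put $\beta=24(\nu+b+2)$.

\begin{theorem}\label{thm1}
Let $F\in C^\infty(\T^b;\mathbb C)$ and let $\Omega$ be arbitrary. For almost every unit vector $e$, the following holds for all $\theta$. Suppose that $\Delta u=Vu$ in $\{x\cdot e>0\}$ and that $|u(x)|\le Ce^{-w(x\cdot e)}$ there. Then $u\equiv0$ in each of these cases:
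\begin{enumerate}
\item[(a)] $w(t)=t^{1+\delta}$ for some $\delta>0$;
\item[(b)] $w(t)=t\log^\beta(2+t)$, $F$ is real analytic and $\Omega$ is Diophantine.
\end{enumerate}
In particular, in either case a solution outside a ball that is $O(e^{-w(|x|)})$ vanishes identically.
\end{theorem}

For the second result put $\N^*(I)=\limsup_{L\to\infty}L^{-d}n_L(I)$. Then $\N(I)\le\N^*(I)$ for open $I$.

\begin{theorem}\label{thm2}
Let $F$ be real and $E>0$. For $|\lambda|\le E$ and $0<\varepsilon\le\frac1{10}$, put $I=(\lambda-\varepsilon,\lambda+\varepsilon)$ and $\ell=\log\frac1\varepsilon$.
\begin{enumerate}
\item[(a)] There are $m$ and $\kappa>0$, depending only on $b$ and $d$, such that $\|F\|_m\le M$ implies
\[
\N^*(I)\le C(b,d,M,E)\,\ell^{-\kappa}\qquad\text{for all }\Omega\text{ and }\theta .
\]
In particular, the integrated density of states is continuous.
\item[(b)] If $F$ is smooth and $\Omega$ is Diophantine, then $\N^*(I)\le C_\kappa\ell^{-\kappa}$ for every $\kappa<1$.
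\item[(c)] If $F$ is real analytic and $\Omega$ is Diophantine, then $\N^*(I)\le C\ell^{-1}(\log \ell)^{\beta d}$.
\end{enumerate}
The constants in (b) and (c) do not depend on $\lambda$, $\varepsilon$ or $\theta$.
\end{theorem}

\begin{example}
Part (a) of each theorem applies to $V=\sum_{j=1}^b a_j\cos(k_j\cdot x+\theta_j)$ with arbitrary real amplitudes and wave vectors. It also applies to any finite sum of smooth periodic potentials with different period lattices.
\end{example}

\begin{remark}
For these potentials, parts (b) and (c) of Theorem \ref{thm2} also improve Theorem \ref{BK} when $d=2,3$. Theorem \ref{thm1}(b) is sharp up to the logarithmic factor, because $\Delta u=u$ has exponentially decaying solutions outside a ball.
\end{remark}

\begin{remark}
Let $F$ be real and smooth, and let $u(t)=e^{-itH}u_0$. If $\sup_t\|e^{|x|^{1+\delta}}u(t)\|_{L^2}<\infty$, then $u_0=0$. Indeed, by the RAGE theorem $u_0$ lies in the closed span of the eigenfunctions. Each eigencomponent of $u_0$ is a limit of time averages of $e^{it\lambda}u(t)$, so it obeys the same weighted bound. It vanishes by interior elliptic estimates and Theorem \ref{thm1}.
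\end{remark}

\begin{remark}
The proofs use both the regularity of $F$ and the finiteness of $b$. We do not settle Simon's problem for general ergodic potentials, and we do not reach a purely exponential threshold in Theorem \ref{thm1}.
\end{remark}

\subsection{Motivation and outline of the proofs}

The plan resembles that of Miao, Song and Zhou \cite{MSZ}. They take the two-step method of Escauriaza, Kenig, Ponce and Vega \cite{EKPV1}, a convexity inequality followed by a Carleman estimate, to manifolds that have no Fourier representation. They do so by fitting the weight to the geometry and by comparing with a model space. The operator \eqref{H} has a similar defect: it has no Floquet representation, which is what Thomas' argument requires. Here one space variable plays the role of time, and the weight is fitted to the arithmetic of $\Omega$. No theorem of \cite{MSZ} is used.

\begin{enumerate}
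\item \textit{Choice of the weight.} The weight is $e^{\tau x\cdot e}$. We choose $e$ so that a frequency has a small component along $e$ only when the whole frequency is small. We then choose $\tau$ in a gap between the scales of the small frequencies. The pigeonhole argument used here is familiar from quantitative equidistribution on tori; see \cite[\S1.1]{Ta}.

\item \textit{Logarithmic convexity.} Near a hyperplane, a solution is controlled by the low tangential frequencies of its Cauchy data, up to an exponentially small error. This is a frequency-truncated form of a classical convexity inequality, in the tradition of \cite{AN}.

\item \textit{The Carleman estimate.} For a general bounded potential, the linear weight gives an estimate on slabs of width of order $\tau$. We reach width $\tau^A$ for every $A$. As in \cite{Th}, the conjugated symbol is large away from a thin strip in frequency space. A product of boundedly many harmonics of the model potential can return to this strip only if its total frequency is zero. The Schur complement on the strip is therefore a Fourier multiplier, up to a very small error. Related normal forms are used at high real energy in \cite{PS}.

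\item \textit{Uniqueness and dimension counting.} Theorem \ref{thm1} follows by cutting off the solution. For Theorem \ref{thm2}, we impose linear conditions on widely spaced hyperplanes and show that an approximate eigenfunction satisfying them is zero. The idea of counting such conditions comes from \cite{CS2,DS,BKl}.
\end{enumerate}

\section{Preliminaries}

We write $\|\cdot\|$ for the $L^2$ norm and for operator norms. Once $e$ is chosen, we use orthonormal coordinates $x=(x_1,x')$ with $x_1=x\cdot e$. The conjugated Laplacian is
\[
P_\tau=e^{\tau x_1}(-\Delta)e^{-\tau x_1}=p(D),\qquad p(\xi)=|\xi|^2-\tau^2+2i\tau\xi_1 .
\]
Bounds denoted by $M$ are always at least $1$.

\subsection{Admissible directions}

A unit vector $e$ is \emph{$c$-admissible} if
\begin{equation}\label{adm}
|n\cdot\Omega e|\ge c\,|n|^{-b-1}|\Omega^Tn|\qquad\text{for all }n\in\Z^b\setminus\{0\}.
\end{equation}

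\begin{lemma}\label{dir}
For every $\Omega$, almost every $e$ is $c$-admissible for some $c>0$. At least one $e$ is $c_0$-admissible, where $c_0>0$ depends only on $b$ and $d$.
\end{lemma}

\begin{proof}
For $k\in\R^d$, the set $\{e:|k\cdot e|<s|k|\}$ has normalized measure at most $C_ds$. Hence \eqref{adm} fails on a set of measure at most $C_d\,c\sum_{n\ne0}|n|^{-b-1}=C(b,d)\,c$.
\end{proof}

\subsection{Approximation of the frequencies}

We look for a matrix $\Omega'$ close to $\Omega$ with the property
\begin{equation}\label{gap}
n\in\Z^b,\ |n|\le N\quad\Longrightarrow\quad \Omega'^{\,T}n=0\quad\text{or}\quad|n\cdot\Omega'e|\ge3\tau^{-1/4}.
\end{equation}

\begin{lemma}\label{freq}
Let $e$ be $c$-admissible and let $A\ge1$ be an integer.
\begin{enumerate}
\item[(a)] There is an integer $T=T(A,b)$ with the following property. For every $N\ge\max(2,b,4/c)$ there are $\tau\in[N,N^T]$ and a real matrix $\Omega'$ such that \eqref{gap} holds and $\|\Omega-\Omega'\|\le\tau^{-2A-1}$.
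\item[(b)] If $\Omega$ is Diophantine, then \eqref{gap} holds for all large $\tau$, with $\Omega'=\Omega$, $N=\tau^{1/T_*}$ and $T_*=4(\nu+b+2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Define $B_0=1$, $T_j=4(B_j+b+2)$ and $B_{j+1}=(2A+1)T_j+b$. Let $T=T_b$. Consider the decreasing sequence of subspaces of $\R^b$
\[
\Lambda_j=\operatorname{span}\{n\in\Z^b:\ |n|\le N,\ |\Omega^Tn|\le N^{-B_j}\}.
\]
There is $j\le b$ with $\Lambda_j=\Lambda_{j+1}$. Let $Q$ be the orthogonal projection onto this space, and set $\tau=N^{T_j}$ and $\Omega'=(1-Q)\Omega$.

If $\Lambda_j=\{0\}$, then $\Omega'=\Omega$. Otherwise, choose a basis $n^1,\dots,n^r$ of $\Lambda_j$ among the vectors that define $\Lambda_{j+1}$. Its Gram determinant is a positive integer. By Cramer's rule, a unit vector of $\Lambda_j$ has coordinates of modulus at most $N^{r-1}$ in this basis. Therefore
\[
\|\Omega-\Omega'\|=\|\Omega^TQ\|\le bN^{b-1-B_{j+1}}\le\tau^{-2A-1}.
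\]

Now let $|n|\le N$. If $n\in\Lambda_j$, then $\Omega'^{\,T}n=\Omega^T(1-Q)n=0$. If not, then $|\Omega^Tn|>N^{-B_j}$. Since $\tau^{-1/4}=N^{-B_j-b-2}$, \eqref{adm} gives
\[
|n\cdot\Omega'e|\ge cN^{-b-1-B_j}-N\tau^{-3}\ge(cN-1)\tau^{-1/4}\ge3\tau^{-1/4}.
\]

(b) For $0<|n|\le N$ we have $|n\cdot\Omega e|\ge cc_1N^{-\nu-b-1}=cc_1N\tau^{-1/4}$.
\end{proof}

\section{Logarithmic convexity across a hyperplane}

In this section $u$ is an $H^2$ function on $\R\times Y$, where $Y$ is a flat torus of dimension $d-1$ and of any size. We assume that
\begin{equation}\label{ineq}
|\Delta u|\le M|u|+|f| .
\end{equation}
Let $\Sigma_r=\{|x_1|\le r\}$. Testing with $\bar u$ times a cutoff in $x_1$ gives the Caccioppoli inequality
\begin{equation}\label{cacc}
\|u\|_{H^1(\Sigma_r)}\le C_M\big(\|u\|_{L^2(\Sigma_{r+1})}+\|f\|_{L^2(\Sigma_{r+1})}\big).
\end{equation}
Let $\Pi_K$ be the projection of $L^2(Y)$ onto the frequencies $|\xi'|\le K$, and put
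\[
D_K=\|\Pi_Ku(0,\cdot)\|+\|\Pi_K\partial_1u(0,\cdot)\| .
\]

\begin{lemma}\label{convex}
For $K\ge10M$,
\begin{equation}\label{three}
\|u\|_{H^1(\Sigma_1)}\le C_M\Big(e^{-2K}\|u\|_{L^2(\Sigma_6)}+e^{2K}\big(D_K+\|f\|_{L^2(\Sigma_6)}\big)\Big).
\end{equation}
The constant does not depend on $Y$.
\end{lemma}

Bounding $D_K$ by the full Cauchy data and optimizing in $K$ gives the usual logarithmic convexity inequality. We need the form \eqref{three} because $D_K=0$ amounts to finitely many linear conditions.

\begin{proof}
Let $\phi(x_1)$ be a cutoff supported in $\Sigma_5$ and equal to $1$ on $\Sigma_4$. Let $y(t)$ and $g(t)$ be the Fourier coefficients at $\xi'$ of $(\phi u)(t,\cdot)$ and $\Delta(\phi u)(t,\cdot)$. Then $y''-\rho^2y=g$, where $\rho=|\xi'|$.

If $\rho>K$, then $y(t)=-\frac1{2\rho}\int e^{-\rho|t-s|}g(s)\,ds$. Since $e^{-K|t|}e^{-\rho|t-s|}\le e^{-K|s|}$, we get
\begin{equation}\label{ode}
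e^{-K|t|}|y(t)|\le\frac1{2K}\int_{-5}^5e^{-K|s|}|g(s)|\,ds .
\end{equation}
If $\rho\le K$, then
\[
y(t)=y(0)\cosh\rho t+y'(0)\frac{\sinh\rho t}{\rho}+\int_0^t\frac{\sinh\rho(t-s)}\rho\,g(s)\,ds ,
\]
with the obvious meaning when $\rho=0$. We have $|\sinh\rho t|/\rho\le e^{K|t|}/(2K)$, and $|t-s|=|t|-|s|$ for $s$ between $0$ and $t$. So \eqref{ode} holds with $|y(0)|+|y'(0)|$ added on the right.

Taking $L^2$ norms in $t\in[-5,5]$ and summing over $\xi'$, we obtain
\[
\|e^{-K|x_1|}\phi u\|\le4D_K+\frac5K\|e^{-K|x_1|}\Delta(\phi u)\| .
\]
By \eqref{ineq}, the last norm is at most
\[
M\|e^{-K|x_1|}\phi u\|+\|f\|_{L^2(\Sigma_5)}+Ce^{-4K}\|u\|_{H^1(\Sigma_5)} .
\]
The first term is absorbed because $K\ge10M$. It follows that
\[
\|u\|_{L^2(\Sigma_2)}\le Ce^{2K}\big(D_K+\|f\|_{L^2(\Sigma_5)}\big)+Ce^{-2K}\|u\|_{H^1(\Sigma_5)} .
\]
Now apply \eqref{cacc} with $r=1$ and $r=5$.
\end{proof}

\section{Carleman estimates on wide slabs}

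A \emph{slab of width $R$} is a set $\{t\le x_1\le t+R\}$ with $t\in\R$.

\begin{definition}
Let $\tau\le R\le e^{\sqrt\tau}$. We call $(\tau,R)$ a \emph{Carleman pair} for $(V,e)$ if
\begin{equation}\label{carl}
\|v\|+\tau^{-1}\|\nabla v\|\le100\,\frac R\tau\,\|(P_{\pm\tau}+V)v\|
\end{equation}
for both signs and for all $v\in H^2(\R^d)$ supported in a slab of width $R$.
\end{definition}

\begin{theorem}[Carleman estimate]\label{carlthm}
Let $V$ be as in \eqref{H}, possibly complex valued. Let $e$ be $c$-admissible and let $A\ge1$ be an integer.
\begin{enumerate}
\item[(a)] Let $T$ be as in Lemma \ref{freq}, and suppose $\|F\|_{AT+1}\le M$. For every $N\ge N_0(A,b,d,c,M)$ there is $\tau\in[N,N^T]$ such that $(\tau,\tau^A)$ is a Carleman pair.
\item[(b)] If $F$ is smooth and $\Omega$ is Diophantine, then $(\tau,\tau^A)$ is a Carleman pair for all large $\tau$.
\item[(c)] If $F$ is real analytic and $\Omega$ is Diophantine, then $(\tau,\exp\tau^{2/\beta})$ is a Carleman pair for all large $\tau$.
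\end{enumerate}
The thresholds in (b) and (c) are uniform in $\theta$. They also stay uniform when $F$ is replaced by $F-\lambda$ with $\lambda$ in a bounded set.
\end{theorem}

\subsection{The model potential}

\begin{proposition}\label{model}
Let $W=\sum_\alpha w_\alpha e^{ik^\alpha\cdot x}$ be a finite sum with $k^\alpha\in\R^d$ and $\sum|w_\alpha|\le M$. Let $J\ge2$ be an integer and put $\sigma=\tau^{-1/4}$. Assume that every sum $k$ of at most $J$ of the vectors $k^\alpha$, with repetitions allowed, satisfies
\begin{equation}\label{sep}
k=0\qquad\text{or}\qquad|k_1|\ge3\sigma .
\end{equation}
If $\tau\ge\tau_0(M)$ and $\tau\le R\le\tau^{J/2}$, then
\[
\|v\|\le18\,\frac R\tau\,\|(P_{\pm\tau}+W)v\|
\]
for all $v\in H^2(\R^d)$ supported in a slab of width $R$.
\end{proposition}

\begin{proof}
We treat $P_\tau$. The other sign follows by the reflection $x\mapsto-x$.

\textit{Step 1: reduction to a strip.} Let $\chi$ denote both the indicator of $\{|\xi_1|\le\sigma\}$ and the corresponding Fourier multiplier. Put $g=(1-\chi)/p$ and $G=g(D)$. Since $|p|\ge2\tau|\xi_1|$, for large $\tau$ we have
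\begin{equation}\label{G}
\|G\|\le\tfrac12\tau^{-3/4},\qquad M\|G\|\le\tfrac12\tau^{-1/2}.
\end{equation}
Let $f=(P_\tau+W)v$ and $v_0=\chi v$. Applying $1-\chi$ and $\chi$ to this equation gives
\begin{equation}\label{split}
v-v_0=Gf-GWv,\qquad P_\tau v_0+\chi Wv=\chi f .
\end{equation}
Iterating the first identity,
\[
v=\sum_{j=0}^{J-1}(-GW)^j(v_0+Gf)+(-GW)^Jv .
\]
Insert this in the second identity. With $B=\sum_{j=0}^{J-1}\chi W(-GW)^j\chi$, the bounds \eqref{G} yield
\begin{equation}\label{red}
\|(P_\tau+B)v_0\|\le2\|f\|+M\tau^{-J/2}\|v\| .
\end{equation}

\textit{Step 2: $B$ is a Fourier multiplier.} Expand each factor $W$ in $\chi W(GW)^j\chi$. A term with indices $\alpha_0,\dots,\alpha_j$ shifts the frequency by $k=k^{\alpha_0}+\dots+k^{\alpha_j}$. Because of the two factors $\chi$, this term vanishes unless $|k_1|\le2\sigma$. By \eqref{sep}, that forces $k=0$. Hence $B=(\chi q)(D)$, where
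\[
q(\xi)=\sum_{j=0}^{J-1}(-1)^j\sum_{k^{\alpha_0}+\dots+k^{\alpha_j}=0}w_{\alpha_0}\cdots w_{\alpha_j}\prod_{i=1}^jg(\xi+s^i),\qquad s^i=k^{\alpha_0}+\dots+k^{\alpha_{i-1}} .
\]
Let $|\xi_1|\le\sigma$. If $s^i=0$, then $g(\xi+s^i)=0$. Otherwise \eqref{sep} gives $|\xi_1+s^i_1|\ge2\sigma$, so $g=1/p$ near $\xi+s^i$. Thus $q$ is smooth on the strip. For $|\eta_1|\ge\sigma$,
\[
\Big|\partial_{\eta_1}\frac1{p(\eta)}\Big|\le\frac{2(|\eta_1|+\tau)}{4\tau^2\eta_1^2}\le\tau^{-1/2}.
\]
It follows that $|\partial_{\xi_1}q|\le M^2\tau^{-1/2}\sum_{j\ge1}j2^{1-j}\le\tau$ for large $\tau$. Therefore
\begin{equation}\label{mono}
\partial_{\xi_1}\operatorname{Im}(p+q)\ge\tau\qquad\text{on }\{|\xi_1|\le\sigma\}.
\end{equation}

\textit{Step 3: the uncertainty principle in $x_1$.} Let
\[
Z=\{\xi:\ |\xi_1|\le\sigma,\ |p(\xi)+q(\xi)|<\tau/(2R)\}.
\]
By \eqref{mono}, each section of $Z$ in the $\xi_1$ direction has length at most $1/R$. Let $\hat v$ be the unitary Fourier transform. The support condition and the Cauchy--Schwarz inequality give
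\[
\sup_{\xi_1}|\hat v(\xi_1,\xi')|^2\le\frac R{2\pi}\int|\hat v(\eta_1,\xi')|^2\,d\eta_1\qquad\text{for a.e. }\xi'.
\]
Hence $\int_Z|\hat v|^2\le\frac14\|v\|^2$, and so
\[
\|v_0\|\le\tfrac12\|v\|+\frac{2R}\tau\|(P_\tau+B)v_0\| .
\]
Combine this with \eqref{red}, the first identity in \eqref{split}, and $R\le\tau^{J/2}$:
\[
\|v\|\le\Big(\frac12+\frac{2M}\tau+\frac M2\tau^{-3/4}\Big)\|v\|+\Big(\frac{4R}\tau+\frac12\Big)\|f\| .
\]
For large $\tau$ the first bracket is at most $\frac34$. The claim follows, since $R\ge\tau$.
\end{proof}

\subsection{Comparison with the model}

\begin{lemma}\label{compare}
Let $\|F\|_1\le M$ and $\tau\ge\tau_1(M,d)$. Suppose that $N$, $\Omega'$ and an integer $J\ge2$ satisfy \eqref{gap} and
\begin{equation}\label{cond}
\tau\le R\le\min(\tau^{J/2},e^{\sqrt\tau}),\qquad\sum_{|n|>N/J}|F_n|\le\frac1R,\qquad\|\Omega-\Omega'\|\le\frac1{\tau R^2}.
\end{equation}
Then $(\tau,R)$ is a Carleman pair for $(V,e)$.
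\end{lemma}

\begin{proof}
Let $v$ be supported in $\{t\le x_1\le t+R\}$. Put $f=(P_{\pm\tau}+V)v$ and $X=\|v\|+\tau^{-1}\|\nabla v\|$. Choose $\phi\in C_c^\infty(\R^{d-1})$ with $\sum_{\mu\in\Z^{d-1}}\phi(\cdot-\mu)^2=1$, and set
\[
\phi_\mu(x')=\phi\Big(\frac{x'}{\tau R}-\mu\Big),\qquad x_\mu=(t,\tau R\mu).
\]
The model potential centered at $x_\mu$ is
\[
W_\mu(x)=\sum_{|n|\le N/J}F_n\,e^{in\cdot(\theta+\Omega x_\mu)}\,e^{in\cdot\Omega'(x-x_\mu)} .
\]
Its frequencies are the vectors $\Omega'^{\,T}n$ with $|n|\le N/J$, so \eqref{gap} implies \eqref{sep}. On the support of $\phi_\mu v$ we have $|x-x_\mu|\le C\tau R$. There \eqref{cond} gives $|V-W_\mu|\le C/R$. By Proposition \ref{model},
\[
\|\phi_\mu v\|\le18\,\frac R\tau\Big(\|\phi_\mu f\|+\frac CR\|\phi_\mu v\|+\|[\Delta,\phi_\mu]v\|\Big),
\]
where we used that $\phi_\mu$ does not depend on $x_1$. Moreover,
\[
\Big(\sum_\mu\|[\Delta,\phi_\mu]v\|^2\Big)^{1/2}\le\frac C{\tau R}\big(\|\nabla v\|+\|v\|\big)\le\frac CR X .
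\]
Taking $\ell^2$ norms in $\mu$, we get $\|v\|\le18R\tau^{-1}\|f\|+C\tau^{-1}X$.

Finally, the identity
\[
\operatorname{Re}(f,v)=\|\nabla v\|^2-\tau^2\|v\|^2+\operatorname{Re}(Vv,v)
\]
gives $\|\nabla v\|\le2\tau\|v\|+\tau^{-1}\|f\|$ when $\tau^2\ge M$. Hence
\[
X\le3\|v\|+\|f\|\le55R\tau^{-1}\|f\|+C\tau^{-1}X ,
\]
and \eqref{carl} follows for large $\tau$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{carlthm}]
In each case we check \eqref{cond}; condition \eqref{gap} comes from Lemma \ref{freq}.

(a) Take $\tau$ and $\Omega'$ from Lemma \ref{freq}(a), and let $R=\tau^A$, $J=2A$ and $m=AT+1$. The first and third conditions in \eqref{cond} hold for large $N$. For the second, $\tau\le N^T$ gives
\[
\sum_{|n|>N/J}|F_n|\le M(J/N)^m\le MJ^mN^{-1}\tau^{-A}\le\tau^{-A}\qquad\text{if }N\ge MJ^m .
\]

(b) Use Lemma \ref{freq}(b) and the same computation, with $m=AT_*+1$.

(c) Take $N=\tau^{1/T_*}$, $\Omega'=\Omega$, $J=\lceil N^{1/2}\rceil$ and $R=\exp N^{1/3}$. Since $\beta=6T_*$, we have $R=\exp\tau^{2/\beta}$. The first condition in \eqref{cond} holds for large $\tau$. By analyticity, the sum in the second is at most $Ce^{-c'N^{1/2}}$ for some $c'>0$. This is less than $1/R$ for large $\tau$.

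The phase $\theta$ enters no threshold. Replacing $F$ by $F-\lambda$ changes only $F_0$, and hence only $M$.
\end{proof}

\section{Proof of Theorem \ref{thm1}}

Let $e$ be admissible. By Lemma \ref{dir}, this excludes only a null set of directions. There is a sequence of Carleman pairs $(\tau,R)$ with $\tau\to\infty$ and
\begin{equation}\label{wR}
w(R-1)\ge\tau(R+1).
\end{equation}
In case (a), use Theorem \ref{carlthm}(a) with $A\delta\ge2$, so that $R^\delta\ge\tau^2$. In case (b), use Theorem \ref{carlthm}(c), for which $\log^\beta R=\tau^2$.

By interior estimates, $u$ is smooth and its derivatives of order at most two are $O(e^{-w(x_1-1)})$ for $x_1\ge1$. Let $\zeta(x_1)$ be a cutoff supported in $[1,R+1]$ and equal to $1$ on $[2,R]$, with $|\zeta'|+|\zeta''|\le C$. Put
\[
\psi(x')=\exp\Big(-\frac{(1+|x'|^2)^{1/2}}{\tau R}\Big),\qquad v=e^{\tau x_1}\psi\zeta u\in H^2(\R^d).
\]
Then $|\nabla\psi|+|\Delta\psi|\le C\psi/(\tau R)$ and $\|\psi\|_{L^2(\R^{d-1})}\le C(\tau R)^{(d-1)/2}$. Since $\Delta u=Vu$,
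\[
(P_\tau+V)v=-e^{\tau x_1}\psi[\Delta,\zeta]u-e^{\tau x_1}[\Delta,\psi](\zeta u).
\]
The second term is bounded pointwise by $C(\tau R)^{-1}(|\nabla v|+|v|)$. For large $\tau$ it is absorbed by the left side of \eqref{carl}.

The first term is supported where $x_1\in[1,2]$ or $x_1\in[R,R+1]$. On the first set it is at most $Ce^{2\tau}\psi$. On the second it is at most $C\psi$, by \eqref{wR}. Using $R\le e^{\sqrt\tau}$, we conclude that
\[
\|v\|\le CR(\tau R)^{(d-1)/2}e^{2\tau}\le e^{5\tau/2}\qquad\text{for large }\tau .
\]

Let $\mathcal K$ be a compact subset of $\{x_1\ge3\}$. For large $\tau$ we have $|v|\ge\frac12e^{3\tau}|u|$ on $\mathcal K$, so $\|u\|_{L^2(\mathcal K)}\le2e^{-\tau/2}$. Letting $\tau\to\infty$ shows that $u=0$ for $x_1\ge3$. The classical unique continuation theorem for bounded potentials now gives $u\equiv0$.

Finally, let $u$ be a solution in $\{|x|>r\}$ that is $O(e^{-w(|x|)})$. Apply the result to $u(\cdot+re)$; this translation changes only $\theta$. Thus $u$ vanishes on a half-space. By unique continuation it vanishes on the connected set $\{|x|>r\}$. \qed

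\section{Proof of Theorem \ref{thm2}}

The next proposition turns a Carleman pair into a bound on the number of approximate solutions. It does not use quasi-periodicity.

\begin{proposition}\label{dim}
Let $\|U\|_\infty\le M$, and let $(\tau,R)$ be a Carleman pair for $(U,e)$ with $\tau\ge\tau_2(M)$. Let $L\ge R$. Suppose that $\mathcal V\subset H^2(\R^d)$ is a linear space of functions supported in $\{|x|\le L\}$, and that
\[
\|(-\Delta+U)u\|\le e^{-3\tau R}\|u\|\qquad\text{for all }u\in\mathcal V .
\]
Then $\dim\mathcal V\le C_dL^d\,\tau^{d-1}/R$.
\end{proposition}

\begin{proof}
Regard each $u\in\mathcal V$ also as a function on $\R\times Y$, with $Y=(\R/4L\Z)^{d-1}$. Let $t_j=jR$ and $K=4\tau$. Consider the conditions
\begin{equation}\label{lin}
\Pi_Ku(t_j,\cdot)=\Pi_K\partial_1u(t_j,\cdot)=0\qquad\text{for all }j\in\Z .
\end{equation}
At most $3L/R$ of the hyperplanes $\{x_1=t_j\}$ meet the ball, and $\Pi_K$ has rank at most $C_d(\tau L)^{d-1}$. So \eqref{lin} consists of at most $C_dL^d\tau^{d-1}/R$ linear conditions. It suffices to show that \eqref{lin} forces $u=0$.

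Let $f=(-\Delta+U)u$, and define
\[
y_j=\|u\|_{H^1(|x_1-t_j|\le1)},\qquad z_j=\|u\|_{L^2(|x_1-t_j|\le6)} .
\]
Let $y$ and $z$ be the $\ell^2$ norms of these sequences. For large $\tau$ the sets $\{|x_1-t_j|\le6\}$ are disjoint. Lemma \ref{convex}, applied at each $t_j$ with $D_K=0$, gives
\begin{equation}\label{y}
y\le C\big(e^{-8\tau}z+e^{8\tau}\|f\|\big).
\end{equation}

Let $S_j=\{t_j\le x_1\le t_{j+1}\}$. Choose a cutoff $\zeta_j(x_1)$ supported in $S_j$ and equal to $1$ on $[t_j+1,t_{j+1}-1]$, with uniformly bounded derivatives. Then
\[
\|(-\Delta+U)(\zeta_ju)\|\le\|f\|_{L^2(S_j)}+C(y_j+y_{j+1}).
\]
The weights $e^{-\tau(x_1-t_j)}$ and $e^{-\tau(t_{j+1}-x_1)}$ are at most $1$ on $S_j$. Applying \eqref{carl} with both signs, we obtain
\begin{equation}\label{slab}
\|e^{-\tau(x_1-t_j)}\zeta_ju\|+\|e^{-\tau(t_{j+1}-x_1)}\zeta_ju\|\le CR\big(\|f\|_{L^2(S_j)}+y_j+y_{j+1}\big).
\end{equation}

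We use \eqref{slab} twice. First restrict its left side to the points within distance $6$ of $\partial S_j$. One of the two weights is at least $e^{-6\tau}$ at each such point, so
\[
z\le y+CRe^{6\tau}(\|f\|+y).
\]
Insert this in \eqref{y}. Since $R\le e^{\sqrt\tau}$, the coefficient of $y$ on the right tends to $0$ as $\tau\to\infty$. Hence $y\le Ce^{8\tau}\|f\|$.

Next, the weights in \eqref{slab} are at least $e^{-\tau R}$ on all of $S_j$. Therefore, for large $\tau$,
\[
\|u\|\le y+CRe^{\tau R}(\|f\|+y)\le e^{2\tau R}\|f\|\le e^{-\tau R}\|u\| .
\]
Thus $u=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
By \eqref{weyl} below, $\N^*(I)$ is bounded in terms of $d$, $E$ and $\|V\|_\infty$. We may therefore assume that $\ell$ is large. Fix a $c_0$-admissible direction $e$, as in Lemma \ref{dir}.

Suppose that $(\tau,R)$ is a Carleman pair for $(V-\lambda,e)$, with $\tau$ large and $4\tau R\le\ell$. Lemma \ref{quasi} provides a space of dimension at least $n_L(I)-C\varepsilon^{-2}L^{d-1}$, consisting of functions supported in $\{|x|\le\sqrt d\,L\}$. On this space,
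\[
\|(H-\lambda)u\|\le C\varepsilon\|u\|\le e^{-3\tau R}\|u\| .
\]
Apply Proposition \ref{dim} with $U=V-\lambda$, divide by $L^d$, and let $L\to\infty$. This gives
\begin{equation}\label{key}
\N^*(I)\le C_d\,\tau^{d-1}/R .
\end{equation}
It remains to choose the pair.

(a) Take $A=d$, $T=T(d,b)$ and $m=dT+1$. Put $\kappa=1/((d+1)T)$ and $N=(\ell/4)^\kappa$. Theorem \ref{carlthm}(a), applied to $F-\lambda$, gives a pair $(\tau,\tau^d)$ with $N\le\tau\le N^T$. Then $4\tau^{d+1}\le\ell$, and \eqref{key} yields
\[
\N^*(I)\le C/\tau\le C\ell^{-\kappa}.
\]
All thresholds depend only on $b,d,M,E$.

(b) In Theorem \ref{carlthm}(b), choose $\tau$ with $4\tau^{A+1}=\ell$. Then $\N^*(I)\le C\ell^{-1+d/(A+1)}$, and $A$ is arbitrary.

(c) In Theorem \ref{carlthm}(c), choose $\tau$ with $4\tau R=\ell$, where $R=\exp\tau^{2/\beta}$. Then $\tau\le(\log\ell)^{\beta/2}$, and
\[
\N^*(I)\le C\tau^d/\ell\le C\ell^{-1}(\log\ell)^{\beta d}. \qedhere
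\]
\end{proof}

\appendix
\section{Compactly supported approximate eigenfunctions}

Let $V$ be real and bounded, and let $I$ be as in Theorem \ref{thm2}. The constants here depend only on $d$, $E$ and $\|V\|_\infty$. Let $H_L$ be the Dirichlet operator on $Q_L=(-L/2,L/2)^d$. Let $\mathcal W$ be its spectral subspace for $I$, with an orthonormal basis of eigenfunctions $\varphi_i$. Domination by the free heat kernel gives
\begin{equation}\label{weyl}
\sum_i|\varphi_i(x)|^2\le e^{E+1}e^{-H_L}(x,x)\le C,\qquad\text{hence}\qquad n_L(I)\le CL^d .
\end{equation}

\begin{lemma}\label{quasi}
For $L\ge10$ there is a space $\mathcal V\subset H^2(\R^d)$ of functions supported in $Q_L$ such that
\[
\dim\mathcal V\ge n_L(I)-C\varepsilon^{-2}L^{d-1},\qquad\|(H-\lambda)v\|\le C\varepsilon\|v\|\quad\text{for }v\in\mathcal V .
\]
\end{lemma}

\begin{proof}
Let $\Gamma$ be the set of points of $Q_L$ within distance $3$ of the boundary. By \eqref{weyl}, the nonnegative form $\|u\|^2_{L^2(\Gamma)}$ on $\mathcal W$ has trace at most $CL^{d-1}$. Hence $\|u\|_{L^2(\Gamma)}\le\varepsilon\|u\|$ on a subspace $\mathcal W'$ of codimension at most $C\varepsilon^{-2}L^{d-1}$.

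Let $0\le\zeta\le1$ be smooth, with derivatives bounded uniformly in $L$. We take $\zeta=0$ within distance $1$ of $\partial Q_L$, and $\zeta=1$ at the points of $Q_L$ at distance at least $2$ from $\partial Q_L$. For $u\in\mathcal W'$ we have $\|(H_L-\lambda)u\|\le\varepsilon\|u\|$. The Caccioppoli inequality in $\Gamma$ then gives
\[
\|[\Delta,\zeta]u\|\le C\big(\|u\|_{L^2(\Gamma)}+\varepsilon\|u\|\big)\le C\varepsilon\|u\| .
\]
Also $\|\zeta u\|\ge(1-\varepsilon)\|u\|$, and $\zeta u\in H^2(\R^d)$ by interior regularity. Take $\mathcal V=\zeta\mathcal W'$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AN} S. Agmon and L. Nirenberg, Lower bounds and uniqueness theorems for solutions of differential equations in a Hilbert space, \emph{Comm. Pure Appl. Math.} 20 (1967), 207--229.

\bibitem{Bo} C. Bordenave, Logarithmic regularity of spectral measures on infinite graphs, arXiv:2606.03006.

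\bibitem{BKe} J. Bourgain and C. E. Kenig, On localization in the continuous Anderson--Bernoulli model in higher dimension, \emph{Invent. Math.} 161 (2005), 389--426.

\bibitem{BKl} J. Bourgain and A. Klein, Bounds on the density of states for Schr\"odinger operators, \emph{Invent. Math.} 194 (2013), 41--72.

\bibitem{CSZ} H. Cao, Y. Shi and Z. Zhang, Anderson localization and H\"older continuity of the integrated density of states for analytic quasiperiodic Schr\"odinger operators, arXiv:2603.07180.

\bibitem{CHK} J.-M. Combes, P. D. Hislop and F. Klopp, An optimal Wegner estimate and its application to the global continuity of the integrated density of states for random Schr\"odinger operators, \emph{Duke Math. J.} 140 (2007), 469--498.

\bibitem{CS1} W. Craig and B. Simon, Subharmonicity of the Lyaponov index, \emph{Duke Math. J.} 50 (1983), 551--560.

\bibitem{CS2} W. Craig and B. Simon, Log H\"older continuity of the integrated density of states for stochastic Jacobi matrices, \emph{Comm. Math. Phys.} 90 (1983), 207--218.

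\bibitem{DS} F. Delyon and B. Souillard, Remark on the continuity of the density of states of ergodic finite difference operators, \emph{Comm. Math. Phys.} 94 (1984), 289--291.

\bibitem{EKPV1} L. Escauriaza, C. E. Kenig, G. Ponce and L. Vega, Hardy's uncertainty principle, convexity and Schr\"odinger evolutions, \emph{J. Eur. Math. Soc.} 10 (2008), 883--907.

\bibitem{EKPV2} L. Escauriaza, C. E. Kenig, G. Ponce and L. Vega, Uniqueness properties of solutions to Schr\"odinger equations, \emph{Bull. Amer. Math. Soc.} 49 (2012), 415--442.

\bibitem{KPS} Yu. Karpeshina, L. Parnovski and R. Shterenberg, Bethe--Sommerfeld conjecture and absolutely continuous spectrum of multi-dimensional quasi-periodic Schr\"odinger operators, arXiv:2010.05881.

\bibitem{KL} V. A. Kondratiev and E. M. Landis, Qualitative theory of second order linear partial differential equations, \emph{Itogi Nauki i Tekhniki, Sovrem. Probl. Mat. Fund. Napravleniya} 32 (1988), 99--215.

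\bibitem{Ku} P. Kuchment, An overview of periodic elliptic operators, \emph{Bull. Amer. Math. Soc.} 53 (2016), 343--414.

\bibitem{LMNN} A. Logunov, E. Malinnikova, N. Nadirashvili and F. Nazarov, The Landis conjecture on exponential decay, arXiv:2007.07034.

\bibitem{Me} V. Z. Meshkov, On the possible rate of decay at infinity of solutions of second order partial differential equations, \emph{Math. USSR-Sb.} 72 (1992), 343--361.

\bibitem{MSZ} C. Miao, Y. Song and R. Zhou, Geometric uncertainty principles for Schr\"odinger evolutions on negatively curved manifolds, arXiv:2605.17233.

\bibitem{PS} L. Parnovski and R. Shterenberg, Complete asymptotic expansion of the integrated density of states of multidimensional almost-periodic Schr\"odinger operators, \emph{Ann. of Math.} 176 (2012), 1039--1096.

\bibitem{Sh} M. A. Shubin, The spectral theory and the index of elliptic operators with almost periodic coefficients, \emph{Russian Math. Surveys} 34 (1979), no. 2, 109--157.

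\bibitem{Si} B. Simon, Schr\"odinger operators in the twenty-first century, in \emph{Mathematical Physics 2000}, Imperial College Press, 2000, 283--288.

\bibitem{Ta} T. Tao, \emph{Higher Order Fourier Analysis}, Graduate Studies in Mathematics 142, Amer. Math. Soc., 2012.

\bibitem{Th} L. E. Thomas, Time dependent approach to scattering from impurities in a crystal, \emph{Comm. Math. Phys.} 33 (1973), 335--343.

\end{thebibliography}

\end{document}
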